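\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tpi}{\widetilde\pi}
\newcommand{\tPi}{\widetilde\Pi}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{thmB}{THEOREM B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Jacquet's conjecture for a prescribed orthogonal group}
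\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a number field with ad\`ele ring $\A$, and let $Q$ be a nondegenerate quadratic form of rank $r$ over $F$. A cuspidal representation $\pi$ of $\GL_r(\A)$ is \emph{distinguished} by $O(Q)$ if
$$\int_{O(Q)(F)\backslash O(Q)(\A)}\varphi(h)\,dh\neq0$$
for some $\varphi\in\pi$. It is the \emph{lift} of a genuine cuspidal representation $\tpi$ of the Kazhdan--Patterson double cover $\widetilde\GL_r(\A)$ if the two have the same Satake parameters at almost all places (\S\ref{hecke}).

Jacquet \cite{J1,J2} conjectured that orthogonal periods detect lifts, and proposed a comparison of relative trace formulas. The fundamental lemma for the unit element is due to Jacquet for $r=2$ and to Mao \cite{M} for $r=3$. Do proved it for every $r$, first in positive characteristic \cite{D1} and then for large residual characteristic (see \cite{D2}).

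This comparison adds up the periods of all quadratic forms, so it is suited to finding \emph{some} orthogonal group that distinguishes $\pi$. Deciding whether a \emph{given} group does is a different problem, because fixing $O(Q)$ imposes a condition at every place. For $r=2$ the answer involves central $L$-values \cite{W}. For odd $r$, Hakim and Lansky \cite{HL} studied the local question for tame supercuspidal representations. We answer the global question for odd $r$, and no $L$-value intervenes. Write $\Wh(\tpi_v)$ for the space of Whittaker functionals of $\tpi_v$.

\begin{thmA}
Assume that $\sqrt{-1}\in F$ and that $r\geq3$ is odd. Let $Q$ be any nondegenerate quadratic form of rank $r$ over $F$, and let $\pi$ be any cuspidal representation of $\GL_r(\A)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\pi$ is distinguished by $O(Q)$.
\item[(ii)] $\pi$ is the lift of a genuine cuspidal representation $\tpi$ such that $\dim\Wh(\tpi_v)\geq2$ at every place $v$ where $O(Q)$ is not split.
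\end{enumerate}
\end{thmA}

Thus non-split orthogonal periods detect exactly the failure of uniqueness of Whittaker models. There is no supercuspidality or ramification hypothesis, and $Q$ may be non-split at dyadic places.

\begin{corollary}\label{cor}
For such $F$ and $r$, the following are equivalent: $\pi$ is a lift; $\pi$ is distinguished by some orthogonal group; $\pi$ is distinguished by the split one. If they hold, there is a finite set of places $S$ such that $\pi$ is distinguished by \emph{every} orthogonal group that is split at $S$.
\end{corollary}

The assumption $\sqrt{-1}\in F$ is customary in the metaplectic literature. It removes signs and real places, and we make it throughout. We do not treat other fields, nor even $r$, where the discriminant of $Q$ would also have to be fixed.

Here is the difficulty. Transposition lifts to an anti-involution $\tau$ of the cover. Under the comparison, the forms similar to $Q$ correspond to test functions $\bigotimes f_v$ with $f_v\circ\tau=\epsilon_v(Q)f_v$ at \emph{all} places, where $\epsilon_v$ is the Hasse invariant. This symmetry is already visible in the two transfer factors of \cite{D1}. On the metaplectic side, translates of the unit element produce sums of products $a(\fk)a'(\fn)$ of Whittaker coefficients. Imposing the symmetry at every place turns these products into Dirichlet convolutions, and one must show that the convolutions do not cancel. When $Q$ is not split, positivity is not available.

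We show that this symmetrization can be inverted in the limit. Let $\Phi$ be a symmetric cuspidal function on two copies of the cover. Let $a_\Phi(\fk,\fn)$ be its Whittaker coefficients, and let $a^{\rm sym}_\Phi(\fk,\fn)$ be the sum over all ways of exchanging the local components of $\fk$ and $\fn$. Theorem B, stated in \S\ref{secB}, says that for suitable cusp forms $\varphi,\varphi'$, a smooth cutoff $w$ and a large constant $A$,
$$\sum_{\fk,\fn}a^{\rm sym}_\Phi(\fk,\fn)\,\overline{a_\varphi(\fk)a_{\varphi'}(\fn)}\,w\Big(\frac{|\fk|}{D}\Big)w\Big(\frac{|\fn|}{D^A}\Big)\longrightarrow C\,\langle\Phi,\varphi\otimes\varphi'\rangle,\qquad C\geq2,$$
as $D\to\infty$. The reason is that metaplectic coefficients are far from multiplicative: as $\fn$ varies, $a(\fk\fn)$ and $a(\fk'\fn)$ are almost uncorrelated. Cancellation of this type was used in half-integral weight by Duke and Iwaniec \cite{DI}. Theorem B and its application to periods are the main new points.

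We also need transfer at all finite places and the fundamental lemma for the whole Hecke algebra. Our proofs of these follow known ideas. The transfer argument is Jacquet's \cite{J3}, and the inversion formula for symmetric matrices is Offen's \cite{O}. Mao and Wan \cite{MaW} use families of Hankel transforms and stable Whittaker integrals for another comparison, and they state that their method also gives the Jacquet--Mao fundamental lemma. We give complete arguments, starting from Do's theorem.

The plan is as follows. Section 2 describes the cover and its anti-involution. Section 3 compares the local integrals $I$ and $J$, and Section 4 compares the global sums. Section 5 proves Theorem B and does not use the comparison. Section 6 deduces Theorem A.

\section{The metaplectic group}

\subsection{The local and the global group}

Let $G=\GL_r$. Let $B=TN$ be the upper triangular Borel subgroup, $\delta$ its modulus character, and $P$ the subgroup with last row $(0,\dots,0,1)$. Let $w_0$ be the antidiagonal permutation matrix, and $a_i(g)$ the $i$-th leading principal minor. Let $X$ be the variety of invertible symmetric matrices, with the right action $x\cdot g={}^tgxg$. We write $R$ for right translation.

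Fix a nontrivial character $\psi$ of $\A/F$ and put $\psi(n)=\psi(\sum n_{i,i+1})$ on $N$. Additive measures are self-dual and $d^\times a=da/|a|$. A \emph{Whittaker function} is a smooth genuine function with $W(ng)=\overline{\psi(n)}W(g)$.

Let $E$ be a completion of $F$. Since $-1$ is a square, the Hilbert symbol satisfies $(a,a)=(a,-1)=1$, and the Weil index $\gamma(a)$ of $\psi(ax^2)$ is a sign. For $t\in T(E)$ put
$$\epsilon(t)=\prod_{i<j}(t_i,t_j),\qquad\gamma(t)=\prod_i\gamma(t_i),\qquad\eta(t)=\prod_i\gamma(t_i)^{r-i}.$$
The first two extend to $G(E)$-invariant functions on $X(E)$. If $r$ is odd, $\epsilon$ is invariant under scaling, and $O(x)$ is split if and only if $\epsilon(x)=1$. By the Hasse--Minkowski theorem, two forms of odd rank over $F$ are similar if and only if all their $\epsilon_v$ agree.

To define $\tG(E)$, restrict Matsumoto's double cover of $\mathrm{SL}_{r+1}(E)$ to the matrices $\mathrm{diag}(g,\det g^{-1})$, and multiply the group law by $(\det g,\det g')$. This is the cover of \cite{KP} with twisting parameter $0$. The Steinberg relations give the following.
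\begin{itemize}
\item The groups $N$ and ${}^tN$ lift canonically. We write $x_{ij}(u)$ for the root elements.
\item The $i$-th diagonal cocharacter lifts to a homomorphism $e_i$. The section $s(t)=e_r(t_r)\cdots e_1(t_1)$ satisfies $s(t)s(t')=\prod_{i<j}(t_i,t'_j)\,s(tt')$.
\item The signed permutation matrices lift to a subgroup which permutes the $e_i$. It contains $w_i=x_{i+1,i}(-1)x_{i,i+1}(1)x_{i+1,i}(-1)$.
\item Transposition lifts to an anti-involution $\tau$ which fixes each $e_i(a)$ and exchanges $x_{ij}(u)$ and $x_{ji}(u)$.
\end{itemize}
In particular
\begin{equation}\label{tau}\tau(s(t))=\epsilon(t)s(t).\end{equation}
Put $g^*=\tau(g)^{-1}$ and $f^\tau=f\circ\tau$. We have $w_0^*=w_0=w_0^{-1}$.

Call $E$ \emph{unramified} if it is non-archimedean, its residue cardinality $q$ is odd, and $\psi$ has conductor $\OO$. Then $K=G(\OO)$ lifts. Every spherical function is $\tau$-invariant, by (\ref{tau}) and the Cartan decomposition. Let $f_0$ be the unit of the genuine Hecke algebra and $\phi_0$ the characteristic function of $X(\OO)$.

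The ad\`elic cover splits over $G(F)$. The splitting is generated by the rational $x_{ij}(u)$ and $e_i(a)$, so $\tau$ preserves it.

\subsection{Howe vectors}

Let $E$ be non-archimedean, and let $K(m)$ be the principal congruence subgroup, lifted to the cover for large $m$. A \emph{box} is a compact open subgroup $N^*\subset N(E)$ defined by bounds on the entries. Put $e_{N^*}=\vol(N^*)^{-1}\int_{N^*}\psi(n)R(n)\,dn$. We need a uniform form of two familiar facts (compare \cite[\S2]{LM}).

\begin{lemma}\label{howe}
For each large $m$ there are arbitrarily large boxes, called $m$-adapted, with the following properties.
\begin{enumerate}
\item For each of them there is a function $\Psi$ on $\widetilde P$, supported above $N\,P(\OO)$, such that $e_{N^*}W=W(1)\Psi$ on $\widetilde P$ for every $K(m)$-invariant Whittaker function $W$.
\item If $\xi,\xi'$ are $K(m)$-fixed vectors of a unitary representation, then $\int_{N^*}\langle R(n)\xi,\xi'\rangle\psi(n)\,dn$ does not depend on the adapted box.
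\item If $E$ is unramified, any $m\geq1$ is allowed, and some adapted box has entries bounded by $q^{Cm}$ with $C=C(r)$. With $P(\OO)$ of volume one, $\vol(N^*)\|\Psi\|^2_{N\backslash P}=\prod_{i<r}(1-q^{-i})^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$. Let $N'$ be adapted in rank $r-1$. Choose $m'$ so that $e_{N'}$ sends $K(m)$-fixed vectors to $K(m')$-fixed vectors. Put $N^*=N'L$, where $L$ is a diagonal lattice in the last column, normalized by $N'$, whose dual $L^\perp$ lies in $\varpi^{m'}\OO^{r-1}$.

On $\widetilde\GL_{r-1}$, the operator $e_L$ multiplies a Whittaker function by the indicator of the condition that the last row lies in $(0,\dots,0,1)+L^\perp$. Such an element is $pk$, where $p$ is in the mirabolic subgroup of rank $r-1$ and $k\in K(m')$ differs from $1$ only in that row. This gives (1). It also gives (3), because $\vol(L)\vol(L^\perp)=1$.

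Let $L_1=\varpi^{-j}\OO^{r-1}$ contain $L$. If $\xi$ is fixed by $K(m')$, the $L_1$-isotypic components of $e_L\xi$ are $[L_1:L]$ translates of $e_{L_1}\xi$ by elements of $K(m')$. Hence $\vol(L)\langle e_L\xi,e_L\xi'\rangle$ does not depend on $L$. This defines a semidefinite form which is relatively invariant under the smaller mirabolic subgroup. Repeating the argument with it gives (2).
\end{proof}

We call $e_{N^*}\xi$ a \emph{Howe vector} if $\xi$ is fixed by $K(m)$ and $N^*$ is $m$-adapted. Whittaker functionals take the same values on $\xi$ and on $e_{N^*}\xi$.

\subsection{The anti-involution and Whittaker functionals}

\begin{lemma}\label{beta}
Let $E$ be non-archimedean, $r$ odd, and $\sigma$ an irreducible unitary genuine representation. There is a nondegenerate bilinear form $\beta$ on $\sigma$ with $\beta(\sigma(g)x,y)=\beta(x,\sigma(\tau g)y)$. It is symmetric or alternating. It is symmetric if $\dim\Wh(\sigma)=1$.
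\end{lemma}

\begin{proof}
The character of $\sigma$ is locally integrable \cite{Li}. On the regular set it is supported above the elements $zg^2$ with $z$ scalar \cite[\S0.1]{KP}. The element $s(z)$ is central and fixed by $\tau$. A matrix is conjugate to its transpose, so $\tau(\tilde g)$ is conjugate to $\pm\tilde g$, and $\tau(\tilde g^2)$ is conjugate to $\tilde g^2$. The character is therefore $\tau$-invariant.

Hence there is an antiunitary operator $C$ with $C\sigma(g)=\sigma(g^*)C$, and $C^2=\pm1$. The form $\beta(x,y)=\langle y,Cx\rangle$ is symmetric or alternating accordingly. The operator $\sigma(w_0)C$ has the same square as $C$ and acts antilinearly on $\Wh(\sigma)$. An antilinear automorphism of a line has positive square.
\end{proof}

\section{The local integrals $I$ and $J$}

\subsection{Definitions}

Put $\cS_I=C_c^\infty(X(E))$. Let $\cS_J$ be the space of smooth genuine functions with $\cW(\tau(n)g)=\overline{\psi(n)}\cW(g)$ and compact support modulo ${}^tN$. Each of them is $\cW_f(g)=\int_Nf(\tau(n)g)\psi(n)\,dn$ for some genuine $f\in C_c^\infty(\tG(E))$. Put
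\begin{align*}
I(t,\phi)&=\delta(t)^{1/4}\eta(t)\int_N\phi({}^tntn)\psi(n)^2\,dn,\\
J(t,\cW)&=\delta(t)^{1/2}\int_N\cW(s(t)n)\psi(n)\,dn,
\end{align*}
and $J(t,f)=J(t,\cW_f)$. We say that $\phi$ and $f$ \emph{match} if $I(\phi)=J(f)$ as functions on $T(E)$. By (\ref{tau}),
\begin{equation}\label{sign}J(t,f^\tau)=\epsilon(t)J(t,f).\end{equation}
The \emph{open cell} is the set where no $a_i$ vanishes. In the coordinates $(t,n)$, the invariant measures on $X$ and on ${}^tN\backslash G$ are $\delta(t)^{1/2}d^\times t\,dn$ and $\delta(t)\,d^\times t\,dn$.

\begin{theorem}[Do; \cite{D1} and {\cite[\S1]{D2}}]\label{do}
If $E$ is unramified and its residual characteristic is large enough in terms of $r$, then $\phi_0$ and $f_0$ match.
\end{theorem}

Do's additive character is our $\psi^2$, and his transfer factor is $\delta^{-1/4}\eta$ when $-1$ is a square. He evaluates at the standard lift of $w_0t$, which changes $J$ by $\epsilon(t)$. This is harmless, since $I(t,\phi_0)=0$ unless $\epsilon(t)=1$.

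\subsection{A Hankel transform}

Let $E$ be non-archimedean and $r\geq2$. Identify functions on $T$ with genuine functions on $\widetilde T$ through $s$. Put
$$\mathcal F_iu(g)=\int\psi(b)|b|^{1/2}u(e_i(b)g)\,d^\times b,\qquad M_iu(t)=\psi(-t_{i+1}/t_i)u(t).$$
By Tate's functional equation, $\mathcal F_i$ is unitary on $L^2(T)$ and is the strong limit of its truncations to annuli. So $H=\mathcal F_1M_1\mathcal F_2\cdots M_{r-1}\mathcal F_r$ is unitary. For $u\in C_c^\infty(T)$, and with $b=t/t'$,
\begin{equation}\label{kernel}
Hu(t')=\int_T\psi\Big(\sum_ib_i-\sum_{i<r}\frac{t'_{i+1}}{t_i}\Big)\prod_{i<j}(b_i,t'_j)\,|\det b|^{1/2}u(t)\,d^\times t.
\end{equation}
Write $k\in C_c^\infty(E^\times)$ as an integral $\int\hat k(\chi)\chi\,d\chi$ of unitary characters. For an operator $U$ put $U_k=\int\hat k(\chi)\chi^{-1}U\chi\,d\chi$, where $\chi$ means multiplication by $\chi\circ\det$. Thus $H_k$ has the kernel (\ref{kernel}) multiplied by $k(\det b)$.

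\begin{proposition}\label{hankel}
All $I(\phi)$ and $J(\cW)$ lie in $L^2(T)$. There are equivariant endomorphisms $\Gamma_k$ of $\cS_I$ and of $\cS_J$ such that
$$I(\Gamma_k\phi)=H_kI(\phi),\qquad J(\Gamma_k\cW)=H_kJ(\cW).$$
\end{proposition}

\begin{proof}
\emph{Reduction.} We use the notation of the side $I$; the side $J$ is the same. Let $N_j$ be $j$-adapted boxes for the relevant character which exhaust $N$. Let $\iota_j:L^2(T)\to L^2(X)$ be the isometry
$$\iota_ju(t\cdot n)=\vol(N_j)^{-1/2}\delta(t)^{-1/4}\eta(t)u(t)\psi(n)^{-2}1_{N_j}(n).$$
The vectors $\phi_j=\vol(N_j)^{1/2}e_{N_j}\phi$ are bounded, by Lemma \ref{howe}(2). For compactly supported $u$ and large $j$ we have $\langle\phi_j,\iota_ju\rangle=\langle I(\phi),u\rangle$. So $I(\phi)\in L^2(T)$ and $\iota_j^*\phi_j\to I(\phi)$ weakly.

Suppose that $\Gamma$ is a unitary operator which commutes with $N$, that the $\Gamma_k$ preserve $\cS_I$, and that $\iota_j^*\Gamma\iota_j\to H$ weakly. Since $H$ is unitary, $\Gamma^*\iota_j-\iota_jH^*\to0$ strongly. The same then holds for $\Gamma_k$ and $H_k$. Hence
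$$\langle I(\Gamma_k\phi),u\rangle=\lim\langle\phi_j,\Gamma_k^*\iota_ju\rangle=\langle I(\phi),H_k^*u\rangle.$$
It remains to construct $\Gamma$ on both sides.

\emph{The side $I$.} With $d^\times x$ the invariant measure, put
$$\Gamma\phi(x')=C\gamma(x')^{r-1}\epsilon(x')\int_X\phi(x)\psi(\tr xx'^{-1})\,|\det xx'^{-1}|^{(r+1)/4}\,d^\times x,$$
where $C=(\gamma(1)|2|^{1/2})^{r(r-1)/2}$. This is the Fourier transform on symmetric matrices followed by inversion, so it is unitary. Its kernel is $G$-invariant. On the support of $\Gamma_k\phi$, both $x'^{-1}$ and $\det x'$ are bounded, so $\Gamma_k\phi\in\cS_I$.

For $t,t'$ in compact sets and large $j$, the kernel of $\iota_j^*\Gamma\iota_j$ involves the Gaussian integral
\begin{multline*}
\int_{N_j}\psi\Big(\sum_{i\leq l}\frac{t_i}{t'_l}n_{il}^2\Big)\psi(n)^{-2}dn\\
=\psi\Big(\sum\frac{t_i}{t'_i}-\sum\frac{t'_{i+1}}{t_i}\Big)\prod_{i<l}\gamma(t_it'_l)\Big|\frac{t'_l}{2t_i}\Big|^{1/2}.
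\end{multline*}
The relation $\gamma(ab)\gamma(1)=\gamma(a)\gamma(b)(a,b)$ gives
$$\prod_{i<l}\gamma(1)\gamma(t_it'_l)=\eta(t)\eta(t')\gamma(t')^{r-1}\epsilon(t')\prod_{i<l}(b_i,t'_l).$$
The absolute values combine to $|\det b|^{1/2}$. We obtain (\ref{kernel}).

\emph{The side $J$.} Put $w=w_{r-1}\cdots w_1$. For $x\in E^{r-1}$, let $u(x)\in{}^tN$ have first column ${}^t(1,x)$ and no other entry off the diagonal. Define
\begin{equation}\label{gammaJ}
\Gamma_k\cW(g)=\iint\cW(e_r(a)wu(x)g)\,\psi(x_1)k(a)|a|^{1-r/2}\,dx\,d^\times a.
\end{equation}
The integrand has compact support. For fixed $a$, this is the invariant integral of $\cW(yg)\psi(\tr y)$ over ${}^tN\backslash{}^tNe_r(a)w\,{}^tN$. So $\Gamma_k\cW$ has the required left equivariance.

We check its support. The integrand vanishes unless $h=wu(x)g$ equals $\tau(n)h_0$ with $h_0$ in a fixed compact set. Averaging $a$ over a small group of units shows that only bounded $n_{r-1,r}$ contribute. Then column $r-1$ of $h^{-1}$, which is the last column of $g^{-1}$, is bounded. So if $t$ is the Iwasawa component of $g$, then $|t_r|$ is bounded below. The $|t_{i+1}/t_i|$ are bounded above by smoothness, and $\det t$ lies in a compact set. Hence $\Gamma_k\cW\in\cS_J$.

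Now consider the bidiagonal element
$$y(b)=e_r(b_r)x_{r-1,r}(1)e_{r-1}(b_{r-1})\cdots x_{12}(1)e_1(b_1).$$
We have $x_{i,i+1}(1)\in{}^tNw_i{}^tN$ and $w_ie_i(b)=e_{i+1}(b)w_i$, and the word $w$ is reduced. Thus $y(b)\in{}^tNe_r(\det b)w\,{}^tN$ in the cover. Its coordinates are $a=\det b$ and $x_i=\pm b_1\cdots b_i$. So (\ref{gammaJ}) equals
$$\int_T\cW(y(b)g)\,\psi\Big(\sum b_i\Big)k(\det b)\,\delta(b)^{1/2}|\det b|^{1/2}\,d^\times b.$$
This is $\Gamma_k$ for a unitary operator $\Gamma$ on $L^2(\widetilde B)$. Namely, $\Gamma$ is the product defining $H$, formed with normalized left translations, and with $M_i$ replaced by left translation by $x_{i,i+1}(1)$. The $\mathcal F_i$ commute with $\iota_j$. For compactly supported $u$ and large $j$, translation by $x_{i,i+1}(1)$ sends $\iota_ju$ to $\iota_jM_iu$. Hence $\Gamma\iota_j-\iota_jH\to0$ strongly.
\end{proof}

\subsection{Transfer}

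\begin{proposition}\label{transfer}
If $E$ is non-archimedean, then $I(\cS_I)=J(\cS_J)$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=1$ being clear. Let $0<i<r$. For functions supported on $\{a_i\neq0\}$, integrate first over the unipotent radical of type $(i,r-i)$. This maps them onto the tensor product of the test spaces of ranks $i$ and $r-i$. For $t=(t',t'')$ we have $s(t)=s(t'')s(t')$ and $\eta(t)=\eta(t')\eta(t'')\gamma(t')^{r-i}$. The remaining normalizing factors depend only on the two determinants, and all these factors can be absorbed into the test functions. By induction $I(\cS'_I)=J(\cS'_J)$, where the prime means support in $\bigcup_{0<i<r}\{a_i\neq0\}$.

Outside this open set, the only orbits on whose stabilizer the character is trivial are those of $zw_0$, $z\in E^\times$ \cite[Theorem 1]{M}. Let $\Lambda_z$ be the orbital integral at $zw_0$. It is a locally constant function of $z$ with compact support. By the localization principle \cite[\S6]{BZ}, a function killed by all $\Lambda_z$ has the same orbital integrals as an element of $\cS'$. In view of Proposition \ref{hankel}, it suffices to show that the functions $z\mapsto\Lambda_z(\Gamma_k\phi)$ with $\phi\in\cS'$ span $C_c^\infty(E^\times)$.

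Let $\Sigma_z$ be the union of the orbits of $\mathrm{diag}(zw'_0,a)$, where $a\in E^\times$ and $w'_0$ has size $r-1$. On both sides, $\Lambda_z(\Gamma_k\phi)$ is the integral over $\Sigma_z$ of $\phi\cdot k(\pm z^{-r}\det)$ against a nowhere vanishing locally constant density. On the side $J$ this is (\ref{gammaJ}) at $g=zw_0$. On the side $I$, the inverses of the points of the orbit of $zw_0$ are the symmetric matrices $y$ with $y_{ij}=0$ for $i+j>r+1$ and $y_{ij}=1/z$ for $i+j=r+1$. The character is $\psi(-z\sum_{i+j=r}y_{ij})$. Fourier inversion gives the conditions $x_{ij}=0$ for $i+j<r$ and $x_{ij}=z$ for $i+j=r$, which define $\Sigma_z$.

The $\Sigma_z$ form a trivial fibration over $E^\times$, closed in $\{a_{r-1}\neq0\}$. Functions $\phi$ supported near one of its points give the characteristic function of any small neighbourhood of any $z$.
\end{proof}

\subsection{The Hecke algebra}\label{hecke}

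Let $E$ be unramified. Let $I^0,J^0$ be the integrals $I,J$ without the character of $N$. Let $y_i$ be translation by $e_i(\varpi^2)$ on functions on $T$. If $h$ is a spherical function on $G$ with Satake transform $\hat h$, then $I^0(R(h)\phi)=\hat h(y)I^0(\phi)$ for $K$-invariant $\phi$.

By the metaplectic Satake isomorphism \cite{FK}, there is a unique genuine spherical $\tilde h$ with Satake transform $\hat h(e_1(\varpi^2),\dots,e_r(\varpi^2))$. It satisfies $J^0(R(\tilde h)\cW)=\hat h(y)J^0(\cW)$. The map $h\mapsto\tilde h$ is a $*$-homomorphism. A spherical representation of $\tG$ has \emph{Satake parameter} $c$ if each $\tilde h$ acts on it by $\hat h(c)$.

\begin{proposition}\label{FL}
If $\phi_0$ and $f_0$ match, so do $R(h)\phi_0$ and $R(\tilde h)f_0$ for every $h$.
\end{proposition}

\begin{proof}
We may assume $r\geq2$. All test functions below are $K$-invariant, and $k$ is invariant under squares of units. Put $\psi^\natural(b)=\int_{\OO^\times}\psi(bu^2)\,du$, with total mass one. It equals $1$ if $v(b)\geq0$, equals $(\sqrt q\,\gamma(b)-1)/(q-1)$ if $v(b)=-1$, and is $0$ otherwise. Put
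$$H_k^0u(g)=\int_Tk(\det b)|\det b|^{1/2}\prod_i\psi^\natural(b_i)\,u(s(b)g)\,d^\times b.$$

\emph{Step 1: $I^0\Gamma_k=H^0_kI^0$ and $J^0\Gamma_k=H_k^0J^0$.} Apply Proposition \ref{hankel} to $R(d)\phi$, or to $R(s(d^2))\cW$, where $d\in T$ and all $|d_i/d_{i+1}|$ tend to $0$. After translating $t$ by $d^2$, the character of $N$ tends to $1$, and the terms $t'_{i+1}/t_i$ in (\ref{kernel}) acquire coefficients which tend to $0$. Average $t'$ over a fixed coset of $T(\OO)^2$. The phase becomes
$$\prod_i\int_{\OO^\times}\psi(b_iu^{-2}-\varepsilon_{i-1}u^2/b_{i-1})\,du,\qquad\varepsilon_0=0,\quad\varepsilon_i\to0.$$
If $v(b_i)\leq-2$, the $i$-th factor vanishes unless $v(b_{i-1}b_i)=v(\varepsilon_{i-1})$. Such pairs $(i-1,i)$ are disjoint, and all other indices have $v(b_j)\geq-1$. Since $v(\det b)$ is bounded, no pair occurs once the $\varepsilon_i$ are small. So $b$ stays in a fixed compact set, and we may pass to the limit.

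\emph{Step 2: the $H_k^0$ generate the Hecke operators.} Take $k(a)=\gamma(a)|a|^{-1/2}$. Read $H^0_1H^0_k$ as a formal series graded by the valuation of the determinant. Each homogeneous part is a finite sum of products of operators with compactly supported $k$. If $bb'=d$, then
$$\gamma(\det b)\,s(b)s(b')=s(d)\prod_i\gamma(b_i)(b_i,d_{i+1}\cdots d_r).$$
Summing over $v(b)$ with the above values of $\psi^\natural$ gives Sali\'e's formula
$$\int\psi^\natural(b)\psi^\natural(d/b)\gamma(b)\Big|\frac db\Big|^{1/2}d^\times b=
\begin{cases}2&d\text{ a square},\ v(d)\geq0,\\-2/(q-1)&d\text{ a square},\ v(d)=-2,\\0&\text{otherwise.}\end{cases}$$
Apply it for $i=r,r-1,\dots,1$ in turn. Each $d_i$ must be a square, so the Hilbert symbols disappear, and
$$H_1^0H_k^0=\prod_i\frac{1-q^{-1}y_i^{-1}}{1-y_i}=\frac{(-q)^{-r}}{y_1\cdots y_r}\exp\sum_{m\geq1}\frac{1-q^m}m\sum_iy_i^m.$$
Its homogeneous parts, together with the central translations $(y_1\cdots y_r)^{\pm1}$, generate all symmetric Laurent polynomials.

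\emph{Step 3: $I^0$ and $J^0$ are injective.} Let $m_i$ be the largest absolute value of an $i\times i$ minor, taken in the first $i$ rows on the side $J$. Choose a point of the support where $(m_1,\dots,m_r)$ is lexicographically maximal. We may take it diagonal, with $|a_i(t)|=m_i$. If the translate of $t$ by $n\in N$ lies in the support, it has the same $m_i$. One of its minors is $a_i(t)n_{ij}$, so $n\in N(\OO)$. The integral at $t$ is therefore not zero.

By these three steps, a single noncommutative polynomial in the $\Gamma_k$ and the central translations acts as $R(h)$ on $\phi_0$ and as $R(\tilde h)$ on $\cW_{f_0}$. It preserves matching, by Proposition \ref{hankel}.
\end{proof}

\subsection{Complex places}

Over $\mathbb C$ the cover splits. We use only functions supported in the open cell, for which transfer is obvious. They suffice by an argument of Shalika, which was extended to spherical spaces in \cite{AG}.

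\begin{lemma}\label{shalika}
A nonzero $(N,\psi^2)$-equivariant distribution on $X(\mathbb C)$ which is an eigenvector of the holomorphic Casimir operator is nonzero on the open cell. The same holds on $G(\mathbb C)$ for $N\times N$.
\end{lemma}

\begin{proof}
Both are symmetric spaces. Let $\Sigma$ be a Borel orbit of maximal dimension which meets the support, and let $x\in\Sigma$ be a monomial point of the support. Suppose that $\Sigma$ is not open. Then the involution $\iota$ attached to $x$ sends some simple root $\alpha$ to a positive root. The differential of the character is the pairing with a regular nilpotent element $Y$. It is nonzero on one of $Y_\alpha\pm\iota Y_\alpha$, where $Y_\alpha$ is a root vector.

With the sign $+$, the character is nontrivial on the unipotent stabilizer of $x$. Bruhat's lemma (see \cite{JSZ}) then excludes $x$ from the support. With the sign $-$, this element is conormal to $\Sigma$, so $Y$ is transverse to $\Sigma$ at $x$. The Casimir operator acts as a nonzero multiple of $Y$ plus an operator tangent to $\Sigma$. So it raises the transverse order, which is impossible for an eigendistribution.
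\end{proof}

\section{The global sums}

Let $Z_+\simeq\mathbb R_{>0}$ be the usual central subgroup. Put $[G]=Z_+G(F)\backslash G(\A)$, and define $[\tG]$ likewise. After a twist, all cuspidal representations are assumed trivial on $Z_+$. Put $W_\varphi(g)=\int_{[N]}\varphi(ng)\psi(n)\,dn$ and $W(\varphi)=W_\varphi(1)$.

Let $S$ be a finite set of places outside which Theorem \ref{do} holds in all ranks $\leq r$. A family $c=(c_v)_{v\notin S}$ of Satake parameters is \emph{moderate} if each $c_v$ is stable under $\alpha\mapsto\bar\alpha^{-1}$ and its entries satisfy $|\alpha|\leq q_v^\vartheta$ for one $\vartheta<1/2$. The parameter of a cuspidal representation of $G(\A)$ is moderate \cite{LRS}.

Let $\Pi_c\subset L^2([G])$ be the closed subrepresentation generated by the $K^S$-fixed Hecke eigenvectors with parameter $c$. Define $\tPi_c$ in the genuine part of $L^2([\tG])$ in the same way, and write $\pr_c$ for both projections. These spaces may grow with $S$. They lie in the discrete spectrum: in the spectral decomposition \cite{MW}, a given Hecke character has measure zero in each Eisenstein family. If $c$ is the parameter of a cuspidal $\pi$, then $\Pi_c=\pi$ by \cite{JS} and multiplicity one.

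\subsection{The sum $I$}

For $\phi\in C_c^\infty(X(\A))$ put $\Theta_\phi(g)=\int_{Z_+}\sum_{x\in X(F)}\phi(x\cdot ag)\,d^\times(a^2)$. This function need not be square integrable. Fix $v_0\notin S$. Let $z$ be the Hecke operator at $v_0$ whose Satake transform is a high power of $\prod_{i\neq j}(y_i-q_{v_0}y_j)$. If $c$ is moderate, then $\hat z(c)\neq0$.

\begin{lemma}\label{L2}
If $\phi_{v_0}$ is $K$-invariant, then $R(z)\Theta_\phi$ and all its derivatives are rapidly decreasing.
\end{lemma}

\begin{proof}
The function has uniform moderate growth. By \cite[I.2.10]{MW}, it suffices to show that its constant term along each radical $U$ of type $(i,r-i)$ vanishes outside a compact part of a Siegel set. This constant term is a sum of $U(\A)$-orbital integrals of points $x\in X(F)$.

If $a_i(x)\neq0$, the product formula bounds $|b_1\cdots b_i|$ on the support, where $b$ is the Iwasawa component and $|\det b|=1$. This confines $b$ to a compact part of the Siegel set.

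For the other terms, let $X'=\{a_i=0\}\subset X(F_{v_0})$. It suffices to show that $R(z)\phi_{v_0}$ has image zero in $C_c^\infty(X')_U$. Spherical vectors of the Levi subgroup inject into the Jacquet module, so we may replace $U$ by $N$. On the normalized Jacquet module, $z$ acts by $\hat z(y)$.

Filter this module by the finitely many $B$-orbits. Each contains a monomial matrix $x$ whose permutation $\sigma$ is a nontrivial involution. Choose $l<\sigma(l)$, and let $\lambda$ be the coroot $(l,\sigma(l))$, which fixes $x$. On the graded piece, $\lambda(\varpi)$ acts through $\delta^{1/2}/\delta_x$, where $\delta_x$ is the modulus on the stabilizer $N_x$. Let $\iota$ be the involution attached to $x$. The positive roots that $\iota$ makes negative pair to zero with $\lambda$ in total. Each pair of distinct positive roots exchanged by $\iota$ contributes one dimension to $N_x$, and cancels. There remain the roots $(m,\sigma(m))$, which do not contribute to $N_x$; their half sum pairs to $1$ with $\lambda$. So $y_l/y_{\sigma(l)}$ acts by $q^{\pm1}$, and a high enough power of the product kills the module.
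\end{proof}

\subsection{The sum $J$ and the comparison}

For genuine $f\in C_c^\infty(\tG(\A))$ put
$$\mathbf K_f(g_1,g_2)=\int_{Z_+}\sum_{\xi\in G(F)}f(\tau(g_1)a\xi g_2)\,d^\times a,\qquad\mathcal P_f(g)=\int_{[N]}\mathbf K_f(n,g)\psi(n)\,dn.$$
The function $\mathcal P_f$ has compact support on $[\tG]$. Put $J_c(f)=W(\pr_c\mathcal P_f)$.

\begin{proposition}\label{global}
Let $c$ be moderate. Let $\phi=\phi_S\otimes\phi_0^S$ and $f=f_S\otimes f_0^S$ match at each place of $S$, with archimedean components supported in the open cell. Then
$$W(\pr_cR(z)\Theta_\phi)=\hat z(c)J_c(f).$$
In particular, if $c$ is the parameter of a cuspidal $\pi$, then $J_c(f)$ equals
$$I_\pi(\phi):=\sum_{\varphi}\langle\Theta_\phi,\varphi\rangle W(\varphi),$$
where $\varphi$ runs over an orthonormal basis of $\pi$.
\end{proposition}

\begin{proof}
Only the open cell contributes to $W(\Theta_\phi)$ and $W(\mathcal P_f)$. The factors $\delta$ and $\eta$ are trivial on $T(F)$. So the two quantities are $\int_{Z_+}\sum_{t\in T(F)}$ of $\prod_vI(at,\phi_v)$ and of $\prod_vJ(at,f_v)$. Proposition \ref{FL} gives
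$$W(R(h)R(z)\Theta_\phi)=W(R(\tilde h)R(\tilde z)\mathcal P_f)$$
for every Hecke operator $h$ outside $S$. The two Hecke spectra lie in a compact metrizable set on which the $\hat h$ form a self-adjoint algebra separating points. Choose $h_j$ with $\hat h_j$ uniformly bounded there and converging pointwise to the indicator of $c$. The operators converge strongly to $\pr_c$. They commute with archimedean derivatives, so by Lemma \ref{L2} and Sobolev's inequality the functions converge locally uniformly. We may pass to the limit under $W$.
\end{proof}

We shall also use translates of $f_0^S$. Let $S'\supset S$ be finite and $g_1,g_2\in\tG(F_{S'\setminus S})$. Write $J'_c$ for the distribution formed with $S'$. The same limiting argument gives spherical functions $h_j$, independent of $g_1,g_2$ and equal to $f_0$ outside $S'$, such that
\begin{equation}\label{enlarge}
J_c\big(f_S\otimes f_0^S(\tau(g_1)\cdot g_2)\big)=\lim_jJ'_c\big(f_S\otimes h_j(\tau(g_1)\cdot g_2)\big).
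\end{equation}

\section{Whittaker coefficients}

\subsection{Statement}\label{secB}

Let $r\geq2$ and let $c$ be moderate. Let $\cC$ be the space of smooth cuspidal vectors of $\tPi_c$ which are fixed by $K^S$ and have a fixed level at the finite places of $S$. The symbol $\|\cdot\|_*$ denotes a Sobolev norm of high order. An element $\Phi$ of $\cC\widehat\otimes\cC$ can be written $\sum\varphi_i\otimes\varphi'_i$ with $\sum\|\varphi_i\|_*\|\varphi'_i\|_*<\infty$. The letters $C$ and $\kappa$ denote large and small positive constants.

An \emph{index} is a family $\fn=(\lambda_v)_{v\notin S}$ of partitions with at most $r-1$ parts, almost all zero. Its norm is $|\fn|=\prod q_v^{|\lambda_v|}$. If $\fk$ and $\fn$ have disjoint supports, $\fk\fn$ is their union. \emph{Any term containing a product of indices whose supports meet is zero.} There are $O(D^{1+\varepsilon})$ indices of norm $\leq D$, and $\fn$ has $O(|\fn|^\varepsilon)$ factorizations. Put
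$$R_\fn=|\fn|^{-1/2}\delta(\varpi^\fn)^{-1/2}R(s(\varpi^\fn)).$$

Fix a Whittaker function $\Psi=\bigotimes_{v\in S}\Psi_v$ on $\widetilde P(F_S)$, of norm one and with compact support modulo $N$. At finite places, $\Psi_v$ is a multiple of a function from Lemma \ref{howe}. Put
$$a_\varphi(\fn)=\int_{N\backslash P(F_S)}W_{R_\fn\varphi}(p)\overline{\Psi(p)}\,dp,$$
and define $a_\Phi(\fk,\fn)$ by bilinearity. Put
$$a^{\rm sym}_\Phi(\fk,\fn)=\sum_{\fk=\fk_1\fk_2,\ \fn=\fn_1\fn_2}a_\Phi(\fk_1\fn_1,\fk_2\fn_2).$$
By our convention, this is the sum over all sets of places in the union of the two supports at which the components of $\fk$ and $\fn$ are exchanged.

A \emph{test form} is a pure tensor $\varphi\in\cC$ in an irreducible representation such that $W_{R_\fn\varphi}=a_\varphi(\fn)\Psi$ on $\widetilde P(F_S)$ for all $\fn$. One obtains test forms by taking Howe vectors at the finite places of $S$, and the vector with Kirillov function $\Psi_v$ at complex places. The latter exists by \cite{Ke}.

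\begin{thmB}
Let $\Phi\in\cC\widehat\otimes\cC$ satisfy $\Phi(g_1,g_2)=\Phi(g_2,g_1)$. Let $\varphi,\varphi'$ be test forms whose representations are isomorphic outside $S$. Let $w\in C_c^\infty((1,2))$ have $\int w\,d^\times x=1$. If $A$ is large enough, then
\begin{multline*}
\lim_{D\to\infty}\sum_{\fk,\fn}a^{\rm sym}_\Phi(\fk,\fn)\,\overline{a_\varphi(\fk)a_{\varphi'}(\fn)}\,w\Big(\frac{|\fk|}D\Big)w\Big(\frac{|\fn|}{D^A}\Big)\\
=2\Big(\sum_{\fa,\fb}|\rho(\fa,\fb)|^2\Big)\langle\Phi,\varphi\otimes\varphi'\rangle.
\end{multline*}
The numbers $\rho(\fa,\fb)$ are defined below. Their series converges and its sum is at least $1$.
\end{thmB}

\subsection{Correlations}

For irreducible $\tpi$, a unit spherical vector $\xi\in\tpi_v$, and a box adapted to $R_\lambda\xi$ and $R_\mu\xi$, put
$$\rho_v(\lambda,\mu)=\prod_{i<r}(1-q^{-i})\int_{N^*}\langle R(n)R_\lambda\xi,R_\mu\xi\rangle\psi(n)\,dn.$$
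Let $\rho_{\tpi}(\fa,\fb)$ be the product of the $\rho_v(\fa_v,\fb_v)$ over the union of the two supports. This is a Hermitian matrix, and its entry at the pair of trivial indices is $1$.

\begin{lemma}\label{RS}
Normalize the measure on $[G]$ suitably. For $\varphi,\varphi'\in\cC$, $w\in C_c^\infty(\mathbb R_{>0})$ and $D\geq1$,
\begin{multline*}
\sum_\fn\int_{N\backslash P(F_S)}W_{R_{\fa\fn}\varphi}(p)\overline{W_{R_{\fb\fn}\varphi'}(p)}\,w\Big(\frac{|\fn|}{D|\det p|}\Big)dp\\
=\int w\,d^\times x\sum_{\tpi}\rho_{\tpi}(\fa,\fb)\langle\varphi_{\tpi},\varphi'_{\tpi}\rangle+O\big(\|\varphi\|_*\|\varphi'\|_*(|\fa||\fb|)^CD^{-\kappa}\big).
\end{multline*}
Here $\tpi$ runs over an orthogonal decomposition into irreducibles. For $w$ with fixed support, the implied constant is a seminorm in $w$.
\end{lemma}

\begin{proof}
This is the Rankin--Selberg method. Let $\Xi$ be a function on $[G]$, rapidly decreasing with its derivatives, and invariant under a principal congruence subgroup $K'$ of index $d$. We claim that
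\begin{equation}\label{equi}
\int_{P(F)\backslash P(\A)}\Xi(p)\,w\Big(\frac1{D|\det p|}\Big)dp=\int w\,d^\times x\int_{[G]}\Xi+O(d^CD^{-\kappa}).
\end{equation}
Here $dp$ is right invariant, and the implied constant is a weighted supremum of derivatives of $\Xi$.

Let $u$ be a nonnegative function of mass one on $\A^r$. Take its archimedean part to be a bump of radius $\varepsilon$ at $e=(0,\dots,0,1)$, and its finite part to be a multiple of the indicator of $eK'$. Put $\mathcal E(g)=|\det g|\sum_{x\in F^r}u(xg)$, and integrate $\Xi w\mathcal E$ over $G(F)\backslash G(\A)$. Unfolding gives the left side of (\ref{equi}), up to $O(\varepsilon)$. On the other hand, remove the primitivity condition by M\"obius inversion. Poisson summation for small divisors and the trivial bound for large ones give
$$\mathcal E(g)=1+O\big((d\|g\|/\varepsilon)^C|\det g|^{1/4}\big),$$
where $\|g\|$ is the height in $[G]$. Taking for $\varepsilon$ a small negative power of $D$ proves (\ref{equi}).

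Now take $\Xi=e_{N^*}R_\fa\varphi\cdot\overline{e_{N^*}R_\fb\varphi'}$, using the boxes of Lemma \ref{howe}(3) on the supports of $\fa$ and $\fb$. The level and all norms are polynomial in $|\fa||\fb|$. The Fourier expansion of cusp forms unfolds the left side of (\ref{equi}) to $N(\A)\backslash P(\A)$. On these supports use Lemma \ref{howe}(1), and at the other places outside $S$ use the Iwasawa decomposition. Dividing by the squared norms of the local functions $\Psi$ gives the lemma.
\end{proof}

The next lemma is where the cover matters. It is false for $\GL_r$ itself.

\begin{lemma}\label{HS}
For some $\kappa>0$, the sum $\sum_{\fa,\fb}|\rho_{\tpi}(\fa,\fb)|^2(|\fa||\fb|)^\kappa$ is bounded uniformly in $\tpi\subset\tPi_c$.
\end{lemma}

\begin{proof}
Fix $v\notin S$, with $c_v=(\alpha_1,\dots,\alpha_r)$. The spherical function of $\tpi_v$ is the pairing of the spherical vectors $f,f'$ of a principal series and its Hermitian dual. Let $\sigma$ be the inducing representation of $\widetilde T$. The Whittaker coinvariants of the smaller Bruhat cells vanish. So for a large box, $e_{N^*}R_\lambda f$ is supported on $\widetilde Bw_0N^*$. Computing the pairing on this cell gives
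$$|\rho_v(\lambda,\mu)|\leq|\langle\mathcal J(R_\lambda f),\mathcal J(R_\mu f')\rangle|,$$
where $\mathcal J$ is the vector-valued Jacquet integral.

We use the formula of Brubaker--Bump--Friedberg and McNamara (\cite{Mc}; see \cite[Theorem 1]{Ice}), which is valid since $q\equiv1\bmod4$:
$$\mathcal J(R_\lambda f)=q^{-|\lambda|/2}\sum_{\mathfrak T}G(\mathfrak T)\,\sigma\big(s(\varpi^{\mathrm{wt}\,\mathfrak T})\big)f(1).$$
Here $\mathfrak T$ runs over the strict Gelfand--Tsetlin patterns with top row $\lambda+(r-1,\dots,0)$. Subtracting the staircase from each row gives partitions $\lambda^{(r)}=\lambda,\lambda^{(r-1)},\dots,\lambda^{(1)}$ with
$$\lambda^{(k+1)}_{i+1}\leq\lambda_i^{(k)}\leq\lambda^{(k+1)}_i+1.$$
The weight has coordinates $|\lambda^{(k)}|-|\lambda^{(k-1)}|$. Let $\ell(\mathfrak T)$ count the equalities on the right. The coefficient $G(\mathfrak T)$ is a product of factors of modulus $\leq1$, of which $\ell(\mathfrak T)$ are Gauss sums of modulus $\leq q^{-1/2}$. The inequalities show that the negative coordinates of the weight sum to at least $-\ell(\mathfrak T)$.

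For a pair of patterns put $\nu=\mathrm{wt}\,\mathfrak T-\mathrm{wt}\,\mathfrak T'$, $\ell=\ell(\mathfrak T)+\ell(\mathfrak T')$ and $m=|\lambda|+|\mu|$. Then $\sum|\nu_i|\leq m+2\ell$. The pairing $\langle\sigma(s(\varpi^\nu))f(1),f'(1)\rangle$ vanishes unless $s(\varpi^\nu)$ commutes with $T(\OO)$, that is, unless
\begin{equation}\label{parity}\nu_i\equiv\nu_1+\dots+\nu_r\pmod2\quad\text{for all }i.\end{equation}
In that case its modulus is $\prod|\alpha_i|^{\nu_i/2}\leq q^{\vartheta(m/2+\ell)}$. Since $\vartheta<1/2$,
$$|\rho_v(\lambda,\mu)|^2\ll(1+m)^Cq^{-(1-\vartheta)m}.$$

This is enough when $m\geq2$. If $m=1$, then (\ref{parity}) forces all $\nu_i$ to be odd and $r$ to be odd. So $r\geq3$ and $\ell\geq1$. Moreover one $\alpha_i$ has modulus one, because $r$ is odd. Therefore $\prod|\alpha_i|^{\nu_i/2}\leq q^{\vartheta\ell}$, and $|\rho_v(\lambda,\mu)|^2\ll q^{-2+2\vartheta}$.

The sum in the lemma is thus an Euler product with factors $1+O(q^{-2+2\vartheta+2\kappa})$. It converges for $\kappa<1/2-\vartheta$.
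\end{proof}

\begin{corollary}\label{three}
Let $\varphi\in\cC$, and let $w$ be as in Theorem B.
\begin{enumerate}
\item $\sum_{|\fn|\leq D}|a_\varphi(\fn)|^2\ll\|\varphi\|_*^2\log2D$.
\item If $\varphi'\in\tpi$ is a test form, then
$$\sum_\fn a_\varphi(\fa\fn)\overline{a_{\varphi'}(\fb\fn)}\,w(|\fn|/D)=\rho_{\tpi}(\fa,\fb)\langle\varphi,\varphi'\rangle+O\big(\|\varphi\|_*(|\fa||\fb|)^CD^{-\kappa}\big).$$
\item If $D'\geq D^C$, then for any complex numbers $x_\fk$,
$$\sum_{D'<|\fn|\leq2D'}\Big|\sum_{|\fk|\leq2D}x_\fk a_\varphi(\fk\fn)\Big|^2\ll\|\varphi\|_*^2\sum_\fk|x_\fk|^2|\fk|^{-\kappa}.$$
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (3), apply Cauchy's inequality to the integral against $\Psi$. Then insert a nonnegative smooth majorant, expand the square, and use Lemma \ref{RS}. In (3) the error is negligible since $D'\geq D^C$. The main term is controlled by Lemma \ref{HS} and
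$$\Big|\sum x_\fk\overline{x_{\fk'}}\rho(\fk,\fk')\Big|\leq\Big(\sum|x_\fk|^2|\fk|^{-\kappa}\Big)\Big(\sum|\rho(\fk,\fk')|^2(|\fk||\fk'|)^\kappa\Big)^{1/2}.$$

For (2) we must remove $|\det p|$ from the cutoff. On the support of $\Psi$ it lies in a compact interval and comes only from the complex places. Let $w_1$ be a cutoff equal to $1$ on a large interval, and put $w_s(x)=x^sw_1(x)$. Mellin inversion on the imaginary axis gives
$$w(|\fn|/D)=\int\hat w(s)\,w_s\Big(\frac{|\fn|}{D|\det p|}\Big)|\det p|^s\,ds.$$
Absorb $|\det p|^s$ into the archimedean Kirillov function of $\varphi'$. By \cite{Ke} and the closed graph theorem, the resulting vectors have Sobolev norms of polynomial growth in $s$. Apply Lemma \ref{RS} and integrate over $s$. The main terms recombine to the stated one, because $\int w(x|\det p|)w_1(x)\,d^\times x=1$.
\end{proof}

\subsection{Proof of Theorem B}

Put $D_1=D^{A_1}$ and $D_2=D^A$, where $A_1$ is large and $A$ is much larger. The sum to be evaluated is
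$$\sum_{\fk_1,\fk_2,\fn_1,\fn_2}a_\Phi(\fk_1\fn_1,\fk_2\fn_2)\,\overline{a_\varphi(\fk_1\fk_2)\,a_{\varphi'}(\fn_1\fn_2)}\;w\Big(\frac{|\fk_1\fk_2|}D\Big)w\Big(\frac{|\fn_1\fn_2|}{D_2}\Big).$$
We divide it into three disjoint ranges.

\emph{The range $|\fn_1|,|\fn_2|>D_1$.} Apply Cauchy's inequality in $(\fn_1,\fn_2)$. By Corollary \ref{three}(1), the sum of the $|a_{\varphi'}(\fn_1\fn_2)|^2$ is $O(D^\varepsilon)$. In the other factor, expand $\Phi=\sum\varphi_i\otimes\varphi'_i$ and divide both variables dyadically. The tensor product of two inequalities (3) bounds the square of this factor by a constant times
$$D^\varepsilon\sum_{D\leq|\fk_1\fk_2|\leq2D}|a_\varphi(\fk_1\fk_2)|^2|\fk_1\fk_2|^{-\kappa}\ll D^{2\varepsilon-\kappa}.$$
So this range contributes $o(1)$.

\emph{The range $|\fn_1|\leq D_1$.} Sum over $\fn_2$ by Corollary \ref{three}(2). The total error is $O(D_1^CD_2^{-\kappa})=o(1)$. Put $\varphi''=\int\Phi(\cdot,g)\overline{\varphi'(g)}\,dg$. The main term is $\sum\rho(\fk_2,\fn_1)\,b(\fk_2,\fn_1)$, where
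$$b(\fk_2,\fn_1)=\sum_{\fk_1}a_{\varphi''}(\fk_1\fn_1)\overline{a_\varphi(\fk_1\fk_2)}\,w(|\fk_1\fk_2|/D).$$
Cauchy's inequality and (1) give $\sum|b(\fk_2,\fn_1)|^2\ll D^\varepsilon$. Fix a small $\theta>0$. By Lemma \ref{HS}, the terms with $|\fk_2||\fn_1|>D^\theta$ contribute $O(D^{\varepsilon-\kappa\theta/2})=o(1)$. For the other terms, (2) applies again and gives
$$b(\fk_2,\fn_1)=\rho(\fn_1,\fk_2)\langle\varphi'',\varphi\rangle+O(D^{-\kappa/2}).$$
The matrix $\rho$ is the same for $\varphi$ and $\varphi'$, and it is Hermitian. So this range tends to $\sum|\rho(\fa,\fb)|^2\langle\Phi,\varphi\otimes\varphi'\rangle$.

\emph{The range $|\fn_2|\leq D_1$.} Since $a_\Phi$ is symmetric, exchanging the subscripts $1$ and $2$ identifies this range with the previous one. \qed

\section{Theorem A follows from Theorem B}

\subsection{Choice of the test function}

For a cusp form $\varphi$ put $\varphi^\dagger(g)=\overline{\varphi(g^*)}$. If $\tpi\subset\tPi_c$ is irreducible and cuspidal, so is $\tpi^\dagger$. The two are isomorphic outside $S$, since spherical functions are $\tau$-invariant. They are also isomorphic at complex places, by the usual description of the contragredient for $\GL_r$. The pairing $\langle\varphi',\varphi^\dagger\rangle$ on $\tpi^\dagger\times\tpi$ is a product of local pairings $\beta_v$. For odd $r$, Lemma \ref{beta} identifies $\tpi^\dagger_v$ with $\tpi_v$, and $\beta_v$ with $\beta$, at every finite place.

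Suppose that $\tPi_c$ is cuspidal, and let $f=f_S\otimes f_0^S$. The projection of $\mathbf K_f$ to $\tPi_c$ in both variables is
$$\Phi_f=\sum_{\varphi}(R(\bar f)\varphi)^\dagger\otimes\varphi,$$
where $\varphi$ runs over an orthonormal basis. It lies in $\cC\widehat\otimes\cC$, because test functions are of trace class on the cuspidal spectrum. We have $J_c(f)=(W\otimes W)(\Phi_f)$ and $\Phi_{f^\tau}(g_1,g_2)=\Phi_f(g_2,g_1)$. For factorizable $f$, the component of $\Phi_f$ in $\tpi^\dagger\otimes\tpi$ is $\bigotimes\Phi_v$, where
\begin{equation}\label{local}
\langle\Phi_v,x\otimes y\rangle=\int f_v(g)\,\overline{\beta_v(x,\tpi_v(g)y)}\,dg.
\end{equation}

\begin{lemma}\label{choice}
Let $r\geq2$, let $\tPi_c$ be cuspidal, and let $\tpi\subset\tPi_c$ be irreducible. One can choose a factorizable $f_S$, a function $\Psi$, and test forms $\varphi\in\tpi^\dagger$, $\varphi'\in\tpi$ with the following properties.
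\begin{enumerate}
\item $\langle\Phi_f,\varphi\otimes\varphi'\rangle\neq0$.
\item There is a factorizable $f'_S$, supported in the open cell at complex places, such that $a_{\Phi_f}(\fk,\fn)$ equals
$$J_c\big(f'_S\otimes f_0^S(s(\varpi^\fk)\cdot s(\varpi^\fn))\big)$$
times the normalizing factors of $R_\fk$ and $R_\fn$.
\item Let $r$ be odd, and let $(\epsilon_v)_{v\in S}$ be signs with $\epsilon_v=1$ whenever $\dim\Wh(\tpi_v)=1$. Then one can also require $f_v^\tau=\epsilon_vf_v$ and $(f'_v)^\tau=\epsilon_vf'_v$ for all $v\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cusp forms are generic, by their Fourier expansion. At a finite $v\in S$, take nonzero Howe vectors $x,y$ for one box, and choose $f_v$ so that (\ref{local}) is not zero.

For (3), note that $\tau$ carries the matrix coefficient of $(x,y)$ to $\pm$ that of $(y,x)$. If $\dim\Wh(\tpi_v)\geq2$, take $x,y$ independent. The two coefficients are then independent, so $f_v$ can be chosen with either sign. If the dimension is one, take $x=y$. The coefficient is then $\tau$-invariant by Lemma \ref{beta}, so we may take $f_v^\tau=f_v$.

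At a complex place, let $\ell$ be the Whittaker functional. By Lemma \ref{shalika}, $(\ell\otimes\ell)(\Phi_v)\neq0$ for some $f_v$ supported in the open cell. There this number depends only on $J(f_v)$, so by (\ref{sign}) we may assume $f_v^\tau=f_v$. The inner product is given by integration over $N\backslash P$ in the Kirillov model \cite{Ba}. So (\ref{local}) is not zero when $x=y$ has as Kirillov function a bump $\Psi_v$ close enough to $1$.

Finally put $f'_v(g)=\iint f_v(\tau(p)gp')\overline{\Psi_v(p)\Psi_v(p')}\,dp\,dp'$, integrated over a compact set of representatives. This gives (2) and preserves the sign under $\tau$.
\end{proof}

\subsection{Cuspidality}

\begin{lemma}\label{cusp}
If $c$ is the parameter of a cuspidal representation of $G(\A)$, then $\tPi_c$ is cuspidal.
\end{lemma}

\begin{proof}
We prove two assertions for moderate $c$, by induction on $r$. Both are meant outside a finite set of places.
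\begin{enumerate}
\item[(a)] If $\tPi_c$ is not cuspidal, then $c$ is the parameter of an automorphic representation of a proper Levi subgroup of $G$.
\item[(b)] If $\tPi_c\neq0$, then $c$ is the parameter of an automorphic representation of $G$.
\end{enumerate}
The lemma follows from (a) and \cite{JS}. For $r=1$ the cover splits and the lift is $\chi\mapsto\chi^2$.

For (a), $c$ is the parameter of a genuine cusp form on a proper Levi subgroup $\prod\GL_{r_i}$ \cite{MW}. Translate this form so that it is nonzero at $1$, enlarge $S$, and restrict it to each block. The Hecke operators of one block have determinants of even valuation, so they commute with those of the others. The restrictions are therefore cuspidal eigenforms, and $c$ is the union of their parameters $c_i$. Twist each restriction by a power of $|\det|$ so that it is trivial on $Z_+$. Its parameter is then stable under $\alpha\mapsto\bar\alpha^{-1}$, and ratios of entries are bounded by $q^{2\vartheta}$. So it is moderate, and (b) applies to it.

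For (b), we may assume by (a) that $\tPi_c$ is cuspidal for every enlargement of $S$. Choose data as in Lemma \ref{choice}. Apply Corollary \ref{three}(2) with trivial $\fa,\fb$ in each variable. It shows that some $a_{\Phi_f}(\fk,\fn)$ is not zero. By (\ref{enlarge}) and Propositions \ref{transfer} and \ref{global}, we get $\Pi_c\neq0$ for a larger $S$.
\end{proof}

\subsection{End of the proof}

Let $r\geq3$ be odd, and let $c$ be the parameter of $\pi$. Write $\mathcal P_x$ for the period over $O(x)$. Up to the normalization of measures, unfolding gives
\begin{equation}\label{unfold}
\langle\Theta_\phi,\varphi\rangle=\sum_{x\in X(F)/G(F)}\int_{O(x)(\A)\backslash G(\A)}\phi(x\cdot g)\,\overline{\mathcal P_x(R(g)\varphi)}\,dg.
\end{equation}
We take $S$ so large that $Q$ is unimodular outside $S$.

\begin{proof}[Proof that \textup{(ii)} implies \textup{(i)}]
Enlarge $S$ so that $\tpi\subset\tPi_c$. By Lemma \ref{cusp} we may apply Lemma \ref{choice}, with $\epsilon_v=\epsilon_v(Q)$. Hilbert reciprocity gives $\prod_{v\in S}\epsilon_v=1$, so $\Phi_f$ is symmetric. By Theorem B, some $a^{\rm sym}_{\Phi_f}(\fk,\fn)$ is not zero.

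Let $S'$ be the union of $S$ and the two supports. By Lemma \ref{choice}(2) and (\ref{enlarge}), we have $J'_c(f'')\neq0$ for a function of the form
$$f''=f'_S\otimes\bigotimes_{v\in S'\setminus S}\Big(h_v\big(s(\varpi^{\fk_v})\cdot s(\varpi^{\fn_v})\big)+h_v\big(s(\varpi^{\fn_v})\cdot s(\varpi^{\fk_v})\big)\Big)\otimes f_0^{S'},$$
with $h_v$ spherical. It satisfies $(f''_v)^\tau=\epsilon_v(Q)f''_v$ at every place.

By Proposition \ref{transfer}, $f''$ matches some $\phi$ which equals $\phi_0$ outside $S'$. By (\ref{sign}), we may restrict each $\phi_v$ to the set $\{\epsilon_v(x)=\epsilon_v(Q)\}$ without changing its orbital integrals. Proposition \ref{global} gives $I_\pi(\phi)\neq0$. So by (\ref{unfold}), $\mathcal P_x$ is nonzero on $\pi$ for some $x$ with $\epsilon_v(x)=\epsilon_v(Q)$ at all places. This form is similar to $Q$, so $O(x)$ is conjugate to $O(Q)$ under $G(F)$.
\end{proof}

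\begin{proof}[Proof that \textup{(i)} implies \textup{(ii)}]
Take $\varphi\in\pi$ with $\mathcal P_Q(\varphi)\neq0$. Enlarge $S$ so that $\varphi$ is $K^S$-fixed and $\A^\times=F^\times F_S^\times\prod_{v\notin S}\OO_v^\times$. Let $\phi=\phi_S\otimes\phi_0^S$, with each $\phi_v$, $v\in S$, supported in the orbit of $Q$.

If $x$ contributes to (\ref{unfold}), then $\det x/\det Q$ defines an unramified extension which is split at $S$. So it is a square. The Hasse invariants of $x$ and $Q$ also agree, so $x$ is equivalent to $Q$. At $v\notin S$, the unimodular forms equivalent to $Q$ make up one $K$-orbit. Taking $\phi_S$ concentrated near $Q$, we get $\langle\Theta_\phi,\varphi\rangle\neq0$.

Since $\pi$ is generic, we get $I_\pi(\phi)\neq0$ after translating $\phi$ and enlarging $S$. By Lemma \ref{shalika}, we may take the archimedean components of $\phi$ in the open cell. Let $f$ match $\phi$. By (\ref{sign}), we may replace $f_v$ by $\frac12(f_v+\epsilon_v(Q)f_v^\tau)$. Proposition \ref{global} gives $J_c(f)\neq0$. By Lemma \ref{cusp}, there is an irreducible cuspidal $\tpi\subset\tPi_c$ with $(W\otimes W)(\bigotimes\Phi_v)\neq0$. Its lift is $\pi$.

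Suppose that $\epsilon_v(Q)=-1$ and $\dim\Wh(\tpi_v)=1$. Then $\beta_v$ is symmetric, so $\Phi_v$ is antisymmetric by (\ref{local}). It is then killed by $\ell\otimes\ell$, where $\ell$ spans $\Wh(\tpi_v)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The equivalences follow at once from Theorem A. Let $\pi$ be the lift of $\tpi$. At almost all places, $\tpi_v$ is spherical and no ratio of its Satake parameters equals $q_v$. So $\tpi_v$ is a full principal series \cite{KLZ}, and $\dim\Wh(\tpi_v)=2^{r-1}\geq2$ by \cite[\S I.3]{KP}. Let $S$ be the set of remaining places.
\end{proof}

\end{document}
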